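\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{assumptions}[lemma]{Assumptions}
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\lie}{\mathfrak{l}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\re}{re}

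\begin{document}

\title[Local Smith--Toda complexes]{Local Smith--Toda complexes in a linear range of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the comodule $E(n)_*/(p,v_1,\dots,v_{n-1})$ is the Johnson--Wilson homology of a homotopy commutative ring spectrum whenever $p>6n$. Earlier existence theorems for these local Smith--Toda complexes rest on the vanishing of obstruction groups and need $p$ to be at least $n^2/2$. We build the spectrum instead from approximate equations for the closed point of Lubin--Tate space. The equations come from the Hasse--Witt operator of the dual $p$-divisible group, which we realize as a power operation. As an application, every simple $E(n)_*E(n)$-comodule is realizable for $p>6n$, and the Morava stabilizer group acts coherently on a Morava $K$-theory.
\end{abstract}

\maketitle

\section{Introduction}

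A homology theory turns spectra into objects of an abelian category, and the realization problem asks which objects arise. There is a general method to attack it, developed by Goerss and Hopkins \cite{GH} and, for homological functors, by Biedermann \cite{Bie}. One lifts an object $A$ through a tower of interpolation categories and meets an obstruction in $\Ext^{s+2,s}(A,A)$ at the $s$-th step. The method is effective when these groups vanish. For the Johnson--Wilson theory $E(n)$ at a prime $p$ this happens for $n^2+n<2p$, by sparseness and finite cohomological dimension, and then every comodule is realizable \cite[Theorem 2.10]{Pst}. The same two facts underlie the computation of Picard groups in \cite{Bie} and the algebraic models of \cite{PP}. All these results need the prime to be quadratic in the height.

The basic test case is the comodule $E(n)_*/I_n$, where $I_n=(p,v_1,\dots,v_{n-1})$. Up to shift it is the only simple $E(n)_*E(n)$-comodule. An $E(n)$-local spectrum realizing it is called a local Smith--Toda complex, since the localization of a finite Smith--Toda complex $V(n-1)$ would be an example. Finite ones are scarce. They exist for $n\le4$ and $p>2n-2$ \cite{Toda}, for $n=5$ and $p\ge11$ \cite{Ang}, and by the recent preprint \cite{OAI} for each $n$ at some prime, while $V((p+1)/2)$ does not exist for $p\ge 7$ \cite{Nave}. Local ones were constructed by Shimomura and Yosimura \cite{SY} for $n^2+n<2p$. The best general bound that we know of is $n^2\le 2p-1$, due to Kato, Shimomura and Shimomura \cite{KSS}. For ring structures in two further cases see \cite{KKOS}.

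In this article we replace the quadratic bound by a linear one. Our main result, Theorem \ref{main}, says that \emph{for every $n\ge1$ and every prime $p>6n$ there is a homotopy commutative and associative $E(n)$-local ring spectrum $V$ with $E(n)_*V\cong E(n)_*/I_n$.}

We do not show that the obstruction groups vanish. Our starting point is that the comodule corresponds to the residue field of the Lubin--Tate ring. If the maximal ideal were generated by a realizable map from a realizable vector bundle of rank $n$, then a symmetric power of its cone would realize the Koszul complex. This use of the symmetric group goes back to J.~Smith \cite[Appendix C]{Rav}. We only find such a map modulo high Adams filtration, but this is enough. In Theorems \ref{existence} and \ref{ring} we show that each obstruction can be removed by giving up one order of the approximation. By sparseness there are only about $n^2/2p$ obstructions.

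The approximate equations are found as follows. The Lie algebra of the Cartier dual of the universal deformation carries the Hasse--Witt operator $y\mapsto y^p$. At the closed point its kernel is a line. If $y$ lifts a generator of this line, then the coordinates of $y^p$ generate the maximal ideal modulo $p$. In Theorem \ref{hassewitt} we realize the Lie algebra by a $K(n)$-local spectrum and the operator by a power operation. The element $y$ is not invariant under the stabilizer group, but its Frobenius twist is invariant to high order. Theorem \ref{constancy} is a homotopy coherent form of this remark, and it is the source of the bound $p>6n$. Its proof adapts Burklund's method \cite{Bur} of making maps vanish for degree reasons in a deformation constructed by Patchkoria and Pstr\k{a}gowski \cite{PP}. The link between Frobenius twists, $p$-th symmetric powers and Steenrod operations is also central to Petrov's work on the de Rham complex \cite{Pet}.

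We do not determine the exact range of existence, and we prove nothing about finite Smith--Toda complexes; see Remark \ref{limits}.

\section{Filtered descent data}

In subsection \ref{sub:D} we set up a category in which a spectrum can be built from its homology one stage at a time. It is a $K(n)$-local variant of the filtered model in \cite{GIKR} and takes the place of the tower of interpolation categories. Subsection \ref{sub:bundles} relates it to spectra, and subsection \ref{sub:null} introduces the Adams filtration in which our approximations are measured.

\begin{assumptions}\label{ass}
Until section \ref{sec:appl} let $n\ge2$ and $p>6n$. Put $q=2p-2$, $\F=\F_{p^n}$ and $W=W(\F)$. Let $E$ be the Lubin--Tate spectrum of the Honda formal group of height $n$ over $\F$. We write $\m\subset E_0$ for the maximal ideal, $\G$ for the universal deformation, $G$ for the extended stabilizer group and $\mu=\F_p^\times$ for its central subgroup of order $p-1$.

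Categories are $\infty$-categories. Tensor products and colimits of $K(n)$-local spectra are localized, so that $E_*P$ denotes completed homology. For $i<p$ we write $\Sym^i$ and $\Lambda^i$ for the usual summands of the $i$-th tensor power.
\end{assumptions}

\subsection{The category $\D$}\label{sub:D}

Let $\bar E=E^{h\mu}$ and $A^s=\bar E^{\otimes(s+1)}$. Then $\bar E_*$ is a Laurent polynomial ring over $E_0$ on a class of degree $q$, and $\pi_*A^s$ is the ring of continuous functions $(G/\mu)^s\to\bar E_*$, see \cite{DH}. It is flat over each factor $\bar E_*$. The $K(n)$-local algebra $E$ admits descent, hence so does $\bar E$ \cite[\S3.3, \S10.2]{Mat}. Thus the category of $K(n)$-local spectra is the totalization of the categories of $K(n)$-local modules over $A^\bullet$, and likewise over $E^{\otimes(\bullet+1)}$.

\begin{definition}
Consider the filtered $\mathbb{E}_\infty$-rings $w\mapsto\tau_{\ge qw}A^s$, $w\in\Z$. Let $\D$ be the totalization over $s$ of their categories of filtered modules. Evaluation at $s=0$ is a conservative symmetric monoidal functor $u$, and we call $uX$ the {\bf underlying object} of $X$. An object is {\bf perfect} if its underlying object is, and it is {\bf free of rank $d$} if $uX\simeq u\one^{\oplus d}$. The perfect objects are dualizable and form a subcategory $\C$.

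We write $X(j)$ for the shift with $X(j)_w=X_{w+j}$, and $\tau\colon X(1)\to X$ for the structure map.
\end{definition}

\begin{remark}\label{tstructure}
Call $X$ connective if $X_w$ is $qw$-connective for all $w$ in every cosimplicial degree. By flatness this defines a monoidal $t$-structure on $\D$ whose truncations are formed degreewise. We write $\pi_i$ for its homotopy objects. The shift $(1)$ raises connectivity by $q$.

A finitely generated $E_0$-module with a continuous semilinear action of $G/\mu$ defines an object of the heart, which has this module in filtration $0$. We denote both by the same symbol. In particular we have commutative algebras
\[ O=\one/\tau=\pi_0\one=E_0\qquad\text{and}\qquad k=E_0/\m \]
in $\C$. The bimodule $O\otimes O$ has just two homotopy objects, and both are symmetric bimodules. Hence for an $O$-module $D$ there is a natural cofiber sequence of $O$-modules
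\begin{equation}\label{OO}
\Sigma D(1)\to O\otimes D\to D .
\end{equation}
Since $E_0$ is regular of dimension $n$, the internal dual $k^*=\Hom_O(k,O)$ is an invertible $k$-module concentrated in degree $-n$, and
\begin{equation}\label{homk}
\Hom_O(k,D)\simeq k^*\otimes_k(k\otimes_OD).
\end{equation}
\end{remark}

\begin{lemma}\label{vanishing}
If $N$ is a $d$-connective perfect $k$-module, then the spectrum $\map(\one,N)$ is $(d-n^2)$-connective.
\end{lemma}

\begin{proof}
By induction over the finite Postnikov tower we may take $N$ in the heart. Then $\map(\one,N)$ is the continuous cochain complex of $G/\mu$ with coefficients in a finite $p$-torsion module. As $p>n+1$, this group has $p$-cohomological dimension $n^2$.
\end{proof}

\subsection{Bundles}\label{sub:bundles}

Passing to the colimit of the filtration and applying descent gives an exact symmetric monoidal functor $\tau^{-1}$ from $\C$ to $K(n)$-local spectra.

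\begin{definition}
A {\bf bundle} is a $K(n)$-local spectrum $P$ such that $\bar E_*P$ is free on finitely many generators of degree $0$. Equivalently, $E_*P$ is even and finite free, and $\mu$ acts trivially on $E_0P$. We put $\nu P=\tau_{\ge q*}(A^\bullet\otimes P)$.
\end{definition}

The object $\nu P$ is free, with $\nu P/\tau=E_0P$ and $\tau^{-1}\nu P=P$. The functor $\nu$ is symmetric monoidal on bundles.

\begin{lemma}\label{lift}
Let $P$ be a bundle, and let $Y$ be a finite extension of objects $\Sigma^d\nu P'$ with $P'$ a bundle and $d>1-q$. Then every map $\tau^{-1}Y\to\Sigma P$ lifts to a map $Y\to\Sigma\nu P$.
\end{lemma}

\begin{proof}
The map $\map(\nu P',\nu P)\to\map(P',P)$ is a totalization of connective covers of spectra with homotopy in degrees divisible by $q$. So its cofiber has homotopy in degrees $\le-q$. It follows that the cofiber of $\map(Y,\Sigma\nu P)\to\map(\tau^{-1}Y,\Sigma P)$ has homotopy in negative degrees only.
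\end{proof}

\subsection{The Adams tower of the residue field}\label{sub:null}

\begin{definition}
A map $g$ in $\D$ is {\bf $k$-null} if $k\otimes g$ is null as a map of $k$-modules. An object has {\bf length $\le r$} if it has a filtration with $r$ layers, each of which underlies a $k$-module. We use the same terms for $O$-modules, with $\otimes_O$ in place of $\otimes$.

Let $J$ be the fiber of $\one\to k$, and let $B_i$ be the cofiber of $J^{\otimes i}\to\one$.
\end{definition}

The map $J\to\one$ is $k$-null. The objects $B_i$ are connective with $\pi_0B_i=E_0/\m^i$, and they form a tower with layers $J^{\otimes i}\otimes k$, starting with $B_1=k$.

\begin{remark}\label{ghost}
Let $g$ be a composite of $r$ $k$-null maps and let $N$ have length $\le r$. Then $N\otimes g$ is null and $g$ induces zero on $[-,N]$. This is clear for $r=1$ and follows by induction in general.
\end{remark}

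\begin{lemma}\label{adic}
The unit $O\to O\otimes B_3$ factors $O$-linearly over $E_0/\m^{5n+1}$.
\end{lemma}

\begin{proof}
By \eqref{OO} the $O$-module $O\otimes B_3$ has length $\le6$. The map $\m\to O$ is $k$-null. By \ref{ghost} it therefore suffices to show that $\m^{i+n}\to\m^i$ is $k$-null for $i\ge1$.

In the Koszul complex of a regular local ring, a cycle with coefficients in $\m^{i+1}$ bounds a chain with coefficients in $\m^i$. So $k\otimes_O\m^{i+1}\to k\otimes_O\m^i$ is zero on homotopy objects. These are concentrated in degrees $0,\dots,n-1$, and hence a composite of $n$ such maps is null.
\end{proof}

\section{Realization from approximate equations}\label{sec:real}

We now reduce the realization problem to the construction of a single map. In \ref{sub:koszul} we turn such a map into a tower of approximate Koszul complexes. The obstruction calculus is carried out in \ref{sub:obs}, and the multiplication is constructed in \ref{sub:mult}.

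\begin{definition}\label{equations}
Let $m\ge2$. A {\bf system of equations of order $m$} is a map $\sigma\colon U\to B_m/p$ in $\D$, where $U$ is free of rank $n-1$, whose image on $\pi_0$ is the maximal ideal of $E_0/(p,\m^m)$.
\end{definition}

In this section we fix an integer $r$ with $qr>n^2+3n$, and we assume that a system of equations of order $m=3r+1$ is given.

\subsection{The Koszul tower}\label{sub:koszul}

\begin{definition}
For $1\le i\le m$ let $C_i$ be the cofiber of $U\to B_m/p\to B_i/p$. For $n\le N\le3n$ we put $Y_i^N=\Sym^NC_i$, and $Y_i=Y_i^n$.
\end{definition}

These objects are perfect and connective with $\pi_0=k$. They form towers in $i$, whose transition maps from index $i$ to index $i-1$ we denote by $t_i$. The unit $\one\to C_i$ gives stabilization maps $Y^N_i\to Y^{N+1}_i$.

\begin{remark}\label{underlying}
Since $U$ is free, $u\sigma$ lifts to a map $uU\to u\one$. Together with $p$, its components form a regular system of parameters of $E_0$. Let $C$ be the cofiber of the resulting map $u\one^{\oplus n}\to u\one$. Then $(\Sym^NC)/\tau$ is the Koszul complex of these parameters, so it is equivalent to $uk$. The map $C\to uC_m$ induces compatible maps
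\[ c_i\colon uk\to uY^N_i/\tau , \]
which are isomorphisms on $\pi_0$.
\end{remark}

\begin{lemma}\label{proconstant}
There are a $k$-module $\bar Y^N$, compatible maps $\rho_i\colon k\otimes Y_i^N\to\bar Y^N$ and maps $s_{i}\colon\bar Y^N\to k\otimes Y^N_{i}$ for $i<m$, such that
\[ k\otimes t_i\simeq s_{i-1}\rho_i . \]
The composite $u\rho_i\circ(k\otimes_Oc_i)$ is an equivalence. The maps $\rho_i$ commute with stabilization, which induces equivalences $\bar Y^N\to\bar Y^{N+1}$.
\end{lemma}

\begin{proof}
The unit $k\to k\otimes B_i$ has the retraction $k\otimes B_i\to k\otimes k\to k$. These retractions are compatible, and their fibers form the tower $k\otimes\Sigma J^{\otimes i}$, whose transition maps are null. So $k\otimes B_i\to k\otimes B_{i-1}$ is homotopic to the retraction followed by the unit.

Let $\bar C$ be the cofiber of $k\otimes U\to k\otimes B_m/p\to k/p$. Taking cofibers of maps out of $k\otimes U$ factors the transition map as $k\otimes C_i\to\bar C\to k\otimes C_{i-1}$. The composite $k\otimes C\to u\bar C$ is an equivalence, and $k\otimes C\simeq u(k\oplus\Sigma k^{\oplus n})$. Now apply $\Sym^N$ over $k$.
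\end{proof}

\begin{lemma}\label{stagezero}
There are compatible $O$-linear maps $f_i\colon k\to Y_i/\tau$ for $i\le m-1$ such that $\rho_i\circ(k\otimes_Of_i)$ is an equivalence. Their cofibers $D_i$ are $1$-connective, and the transition maps $D_i\to D_{i-1}$ are $k$-null.
\end{lemma}

\begin{proof}
By \ref{proconstant} the top homotopy object of $\bar Y^n$ is a $k$-module $\lambda$ of rank one in degree $n$. So $\chi=k^*\otimes_k\Sigma^n\lambda$ lies in the heart. By \eqref{homk} and adjunction, the composite of $\Sigma^n\lambda\to\bar Y^n$ with $s_{m-1}$ corresponds to an $O$-linear map $f\colon\chi\to Y_{m-1}/\tau$.

On underlying objects, $s_{m-1}$ is identified with $k\otimes_Oc_{m-1}$ by \ref{proconstant}. Under \eqref{homk} the top homotopy of $k\otimes_Ok$ corresponds to $\pi_0\Hom_O(k,k)$. So $uf$ is an isomorphism $u\chi\cong uk$ followed by $c_{m-1}$. In particular $f$ is an isomorphism on $\pi_0$, which identifies $\chi$ with $k$. Put $f_{m-1}=f$ and define the other $f_i$ by composition.

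Only the last claim remains. The map $\epsilon=\rho_i\circ(k\otimes_Of_i)$ is an equivalence and $s_{i-1}\epsilon\simeq k\otimes_Of_{i-1}$. Therefore $k\otimes t_i$ factors over $k\otimes_Of_{i-1}$, and the composite $k\otimes Y_i\to k\otimes_OD_i\to k\otimes_OD_{i-1}$ is null. Its first map is a split epimorphism, because $k\otimes_Of_i$ is a split monomorphism.
\end{proof}

\subsection{The obstruction calculus}\label{sub:obs}

The reduction of $Y_i$ differs from $k$ by the error term $D_i$. We will push this error into higher and higher degrees.

\begin{theorem}\label{existence}
There are a connective perfect object $X$ with $X/\tau\simeq k$ and a map $X\to Y_{2r+1}$ whose reduction is $f_{2r+1}$.
\end{theorem}

\begin{proof}
Put $m_j=\max(m-1-j,\,2r+1)$. We construct towers $Y_{i,j}$, $1\le i\le m_j$, for all $j\ge0$, together with cofiber sequences of towers of $O$-modules
\begin{equation}\label{stage}
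k\to Y_{i,j}/\tau\to D_i(j).
\end{equation}
We start with $Y_{i,0}=Y_i$. Given the $j$-th tower, let $Y_{i,j+1}$ be the fiber of the composite $Y_{i,j}\to Y_{i,j}/\tau\to D_i(j)$. Its reduction is the fiber of $Y_{i,j}/\tau\to O\otimes D_i(j)$. Comparing with \eqref{stage} by means of \eqref{OO}, we get a cofiber sequence of towers
\[ D_i(j+1)\to Y_{i,j+1}/\tau\to k\xrightarrow{\ o_i\ }\Sigma D_i(j+1). \]
By \eqref{homk} and \ref{stagezero} the transition maps induce zero on $O$-linear maps out of $k$. Hence $o_i=0$ for $i<m_j$. If $j+1\ge r$, then even $o_{m_j}$ vanishes, by \eqref{homk} and \ref{vanishing}, because $1+q(j+1)-n>n^2$. Since $m_{r-1}=2r+1$, we have $o_i=0$ for $i=m_{j+1}$ in either case.

Choose a section $k\to Y_{i,j+1}/\tau$ at this index and compose it with the transition maps. This gives \eqref{stage} for $j+1$, and the new map out of $k$ lifts the previous one.

Let $X=\lim_jY_{2r+1,j}$. The connectivity of the fibers $\Sigma^{-1}D_{2r+1}(j)$ tends to infinity, so the limit is connective and can be formed in each cosimplicial degree. By \eqref{stage} the induced map $k\to X/\tau$ is an equivalence. Thus $uX$ is the filtration $\tau_{\ge q*}$ of an $\bar E$-module with homotopy $\bar E_*/\m$. As $\bar E_*/\m$ has a finite free resolution, $X$ is perfect.
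\end{proof}

\subsection{The multiplication}\label{sub:mult}

\begin{theorem}\label{ring}
The object $X$ of \ref{existence} is a commutative monoid in the homotopy category of $\D$, inducing the given multiplication on $\pi_0X=k$.
\end{theorem}

\begin{proof}
We first note that
\begin{equation}\label{truncate}
[X^{\otimes a},X]\to[X^{\otimes a},X/\tau^r]\quad\text{is bijective for }0\le a\le3 .
\end{equation}
Indeed, $k\otimes X=k\otimes_Ok$ has homotopy in degrees $0,\dots,n$. So $\map(X^{\otimes a},k(j))$ is $(qj-3n-n^2)$-connective by \ref{vanishing}, and $X(r)$ has a complete filtration with layers $k(j)$ for $j\ge r$.

For $i\le2r+1$ let $\iota_N\colon X\to Y_i\to Y_i^N$ be the composite and let $Z_i^N$ be its cofiber. The map $\rho_i\circ(k\otimes\iota_N)$ is an equivalence. So the maps $Z^N_i\to Z^N_{i-1}$ are $k$-null, by the last paragraph of the proof of \ref{stagezero}. For $a\ge1$ the dual of $X^{\otimes a}$, tensored with $\one/\tau^r$, has length $\le r$. By \ref{ghost}, $r$ consecutive transition maps therefore induce zero on $[X^{\otimes a},Z^N_i/\tau^r]$, in all degrees. The long exact sequences give two consequences for $a\ge1$:
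\begin{itemize}
\item[(i)] The map $[X^{\otimes a},X/\tau^r]\to[X^{\otimes a},Y^N_{r+1}/\tau^r]$ is injective.
\item[(ii)] Its image contains every class that comes from $Y^N_{2r+1}/\tau^r$.
\end{itemize}

We write $\equiv$ for equality of maps to $Y_{r+1}^N/\tau^r$, and a dot for the product of symmetric powers. By (ii) and \eqref{truncate} there is a map $\gamma\colon X\otimes X\to X$ with $\iota_{2n}\gamma\equiv\iota_n\cdot\iota_n$. Stabilization is multiplication by the unit, so
\[ \iota_{3n}\gamma(\gamma\otimes1)\equiv(\iota_{2n}\gamma)\cdot\iota_n\equiv\iota_n\cdot\iota_n\cdot\iota_n\equiv\iota_{3n}\gamma(1\otimes\gamma). \]
By (i) and \eqref{truncate}, $\gamma$ is associative. It is commutative for the same reason.

As $X/\tau^r$ has length $\le r$, the composite $\Sigma^{-1}Z_{r+1}^n\to\Sigma^{-1}Z_1^n\to X\to X/\tau^r$ is null by \ref{ghost}. So $X\to X/\tau^r$ extends over $Y_{r+1}$. Restricting to the unit of $Y_{r+1}$ and using \eqref{truncate}, we get a map $\eta\colon\one\to X$ which is the unit on $\pi_0$. Multiplication by $\eta$ is an equivalence modulo $\tau$, hence an equivalence. Thus there is $\eta'\colon\one\to X$ with $\eta\eta'=\eta$, and by associativity $\eta'$ is a unit for $\gamma$.
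\end{proof}

\section{The Hasse--Witt operator}

This section supplies the geometric input. In \ref{sub:H1} we realize first cohomology groups of group schemes, using roots of unity to split them off. We apply this to the Tate module of $\G$ in \ref{sub:lie} and to a Dieudonn\'e module in \ref{sub:crystal}.

\subsection{Realizing first cohomology}\label{sub:H1}

\begin{lemma}\label{H1}
Let $N^\bullet$ be a cosimplicial $K(n)$-local spectrum such that every $E_*N^t$ is even and pro-free. Suppose that the cohomology of $E_0N^\bullet/\m$ is concentrated in degree $1$ and has finite dimension $d$. Then $P=\Sigma\Tot N^\bullet$ has even homology, free of rank $d$. For every Artinian quotient $R$ of $E_0$ there is a natural isomorphism $E_0P\otimes R\cong H^1(E_0N^\bullet\otimes R)$.
\end{lemma}

\begin{proof}
A map of pro-free modules which is injective modulo $\m$ is split injective \cite[Appendix A]{HS}. So we can split off contractible summands degree by degree, and $E_0N^\bullet$ is chain homotopy equivalent to $E_0^d$ in degree $1$. This persists after completed base change to $E^{\otimes(s+1)}$. Hence the spectral sequence of $\Tot(E^{\otimes(s+1)}\otimes N^\bullet)$ collapses, and these totalizations are free modules compatible with base change in $s$. They form a descent datum with limit $\Tot N^\bullet$. Therefore $E\otimes\Tot N^\bullet\simeq\Tot(E\otimes N^\bullet)$.
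\end{proof}

By a {\bf lattice} we mean a finite free $W$-module with a continuous semilinear action of $G$.

\begin{lemma}\label{lattices}
Let $\Gamma\to\Gamma_0$ be a map of lattices of rank $\le p-2$. Then $E_*\otimes_W\Gamma\to E_*\otimes_W\Gamma_0$ is induced by a map of $K(n)$-local spectra.
\end{lemma}

\begin{proof}
There is a contravariant functor $S\mapsto R_S$ from finite continuous $G$-sets to $K(n)$-local commutative algebras which takes products to tensor products, such that $E_*R_S$ is the ring of functions $S\to E_*$, see \cite{DH} and \cite[\S10.2]{Mat}. We extend it to profinite $G$-sets by filtered colimits. For $\Gal=\Gal(\F/\F_p)$ the ring $\pi_0R_{\Gal}$ is a $W$-algebra.

Let $\Gamma^\vee$ be the dual lattice, and let $R^\bullet$ be the value of the functor on the nerve of the group $\Gamma^\vee$. The Teichm\"uller group $\F^\times\subset W^\times$ acts $G$-equivariantly on $\Gal\times(\Gamma^\vee)^t$ by $a(\sigma,z)=(\sigma,\sigma(a)z)$. So the element $\varepsilon=(p^n-1)^{-1}\sum_aa^{-1}[a]$ of $W[\F^\times]$ acts on $R_{\Gal}\otimes R^\bullet$. Consider the composite
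\[ R^\bullet\to R_{\Gal}\otimes R^\bullet\xrightarrow{\ \varepsilon\ }R_{\Gal}\otimes R^\bullet\xrightarrow{\ \mathrm{tr}/n\ }R^\bullet . \]
On homology it is the projection onto the functions with $f(az)=af(z)$ for all $a\in\F^\times$. Let $N^\bullet$ be its telescope.

The cohomology of $E_0R^\bullet/\m$ is the exterior algebra on $\Hom_{\Z_p}(\Gamma^\vee,\F)$. The weights of $\F^\times$ on it are the sums $\sum_{i<n}a_ip^i$ with $0\le a_i\le\operatorname{rank}\Gamma\le p-2$. Such a sum is congruent to $1$ modulo $p^n-1$ only if it equals $1$. So the part of weight one is $\Hom_W(\Gamma^\vee,\F)$ in degree $1$, and \ref{H1} yields a spectrum with homology $\Hom_W(\Gamma^\vee,E_*)$. The construction is natural in $\Gamma$.
\end{proof}

\subsection{The Lie algebra of the Cartier dual}\label{sub:lie}

Since $n\ge2$, the dual $p$-divisible group $\G^\vee$ is connected. So it is a formal Lie group of dimension $n-1$ \cite{Tate}. Let $\lie$ be its Lie algebra. For an Artinian quotient $R$ of $E_0/p$, Cartier duality identifies $\lie\otimes R$ with the primitive elements of
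\[ \mathcal{O}(\G[p])\otimes R=R[[x]]/[p](x). \]
The {\bf Hasse--Witt operator} is the map $y\mapsto y^p$ on these primitives. We take $x$ to lift the Honda coordinate. Then $x^{p^{n-1}}$ is primitive modulo $\m$ and spans a $G$-stable line $\kappa\subset\lie/\m$.

\begin{lemma}\label{content}
If $y\in\lie$ lifts a generator of $\kappa$, then the coordinates of $y^p\in\lie/p$ generate the maximal ideal of $E_0/p$.
\end{lemma}

\begin{proof}
The coordinates lie in $\m$, because $x^{p^n}=0$ in $\mathcal{O}(\G[p])/\m$. Over $R=E_0/(p,\m^2)$ the element $y^p$ is a unit multiple of $x^{p^n}$. Up to sign, the coordinates of $x^{p^n}$ in the basis $1,x,\dots,x^{p^n-1}$ are the lower coefficients of the Weierstrass polynomial of $[p](x)$. These cut out the locus of height $n$, so they generate $\m R$. They are linear combinations of the coordinates of $y^p$ in $\lie\otimes R$, and Nakayama's lemma finishes the proof.
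\end{proof}

The group $\mu$ acts on $\lie$ by a character $a\mapsto a^{\pm1}$. Choose $e=\pm1$ such that it acts trivially on $\lie\otimes E_{2e}$, and put $c=2e-1$. Let $\Sg$ be the symmetric group on $p$ letters and consider the $p$-local spectrum with $\Sg$-action
\[ T=\Sigma^{2-p-cp}(S^c)^{\otimes p}. \]
It is a sphere of dimension $2-p$ whose homology is the sign representation. We use the notation of appendix \ref{app:cells}. In particular the two bottom cells of $T_{h\Sg}$ form a Moore spectrum $S/p$.

\begin{theorem}\label{hassewitt}
There are bundles $Q$ and $Q'$ of rank $n-1$, with $E_0Q=\lie\otimes E_{2e}$, and a map
\[ \varphi\colon T\otimes_\Sg Q^{\otimes p}\to\Sigma Q' \]
with the following property. Let $y\colon\bar E\to\bar E\otimes Q$ be an $\bar E$-linear map which lifts a generator of $\kappa\otimes E_{2e}$. Then the composite
\[ \bar E/p\to\bar E\otimes T_{h\Sg}\xrightarrow{\ y^{\otimes p}\ }\bar E\otimes(T\otimes_\Sg Q^{\otimes p})\xrightarrow{\ \varphi\ }\Sigma\bar E\otimes Q' \]
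is an element of $E_0Q'/p$ whose coordinates generate the maximal ideal of $E_0/p$.
\end{theorem}

\begin{proof}
Let $R^t$ be the colimit over $i$ of the $K(n)$-local duals of the spaces $B(\Z/p^i)^t$, taken along the projections $\Z/p^{i+1}\to\Z/p^i$. The bar construction makes $R^\bullet$ a cosimplicial commutative algebra. Classifying spaces of finite groups are $K(n)$-locally dualizable \cite[\S8]{HS}. So $E_0R^\bullet$ is the completed cobar complex of the Hopf algebra $\operatorname{colim}_i\mathcal{O}(\G[p^i])$, and it is pro-free.

The dual of this Hopf algebra is $\mathcal{O}(\G^\vee)$, a power series ring on $n-1$ variables. Hence the cohomology of $E_0R^\bullet/\m$ is the exterior algebra on $\lie/\m$. The Teichm\"uller units in $\Z_p^\times$ act on $R^\bullet$, with weight $s$ on $H^s$. Let $N^\bullet$ be the summand of weight one. As $n-1<p$, Lemma \ref{H1} applies to it. We get $\Tot N^\bullet=\Sigma^cQ$ for a bundle $Q$ with $E_0Q=\lie\otimes E_{2e}$.

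Now $\Sigma^cQ$ is a retract of the commutative algebra $\Tot R^\bullet$. Multiplication gives a map $((\Sigma^cQ)^{\otimes p})_{h\Sg}\to\Sigma^cQ$. We let $\varphi$ be its suspension by $2-p-cp$, so that $Q'=\Sigma^{-eq}Q$.

To evaluate the composite we extend scalars to $E$ and use the filtered commutative algebra $\Tot\tau_{\ge2*}(E\otimes R^\bullet)$. The class $y$ lifts to filtration $e$. The summand of weight one has cohomology in a single degree, so the answer can be read off in the associated graded algebra. This is the tensor product of the $\mathbb{E}_\infty$-algebra $\Tot E_0R^\bullet$ with $E_*$. Write $y=y_0\otimes\beta$ with $y_0\in\lie$ and $\beta$ a generator of $E_{2e}$. The top cell of $S/p$ carries the lowest power operation on a class of odd degree. So by the Cartan formula the composite is a unit multiple of $P^0(y_0)\otimes\beta^p$, where $P^0(y_0)\in H^1(E_0R^\bullet/p)$.

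On the cohomology of a cosimplicial commutative $\F_p$-algebra, $P^0$ is induced by the Frobenius, compare \cite{May,Pet}. We recall the reason in degree $1$. The universal example is the cobar complex of $\F_p[z]$ with $z$ primitive. There $P^0z$ is a multiple of $z^p$ by homogeneity, and the multiple is $1$ because $P^0$ is the identity on $H^1(\Z/p;\F_p)$. Thus $P^0(y_0)=y_0^p$, and \ref{content} applies.
\end{proof}

\subsection{A constant lattice}\label{sub:crystal}

The line $\kappa$ has no preferred lift to $\lie$. The next lemma shows that, to high order, the orbit of a suitable lift lies in the image of a lattice of small rank.

\begin{lemma}\label{crystal}
There are a cofiber sequence $M'\to M\to L$ of free objects of $\D$ of ranks $n$, $n+1$ and $1$, and a map
\[ g\colon M\to\nu Q\otimes O\otimes B_3 , \]
such that the induced map $M\to\nu Q\otimes k$ is null on $M'$ and has image $\kappa\otimes E_{2e}$ on $\pi_0$.
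\end{lemma}

\begin{proof}
Let $R=E_0/\m^{5n+1}$. As $5n+1\le p-1$, the ideal $\m R$ has nilpotent divided powers with $\gamma_i=0$ for $i\ge p$. They are $G$-invariant and compatible with those on $pW$.

The Lie algebra of the universal vector extension of a $p$-divisible group is a crystal on nilpotent divided power thickenings, functorially in the special fiber \cite[Chapter IV]{Mes}. Let $\Delta$ be its value on $W$ for the special fiber of $\G^\vee$. This is a lattice of rank $n$. The value on $R$ is then $\Delta\otimes_WR$, and it maps onto $\lie\otimes R$. By functoriality we obtain a $G$-equivariant $W$-linear map $\Delta\to\lie\otimes R$ whose composite to $\lie/\m$ is surjective.

Let $\Delta'\subset\Delta$ be the preimage of $\kappa$, and let $\Gamma_0$ be the Teichm\"uller lift of $\kappa$, a lattice of rank one. The lattice $\Gamma=\Delta'\times_\kappa\Gamma_0$ has rank $n+1$ and maps onto $\Gamma_0$. The kernel of $\Gamma\to\Gamma_0$ maps to zero in $\lie/\m$. The group $\mu$ acts on all these lattices by the same character as on $\lie$. So \ref{lattices}, followed by a shift, gives a map of bundles which induces $\Gamma\otimes_WE_{2e}\to\Gamma_0\otimes_WE_{2e}$ on $E_0$. Let $M\to L$ be its image under $\nu$, with fiber $M'$.

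The map $\Gamma\to\lie\otimes R$ defines a map $M/\tau\to\nu Q\otimes E_0/\m^{5n+1}$ in the heart, and \ref{adic} turns it into $g$. The last assertion can be checked on $\pi_0$, because $M'$ is connective and $\nu Q\otimes k$ lies in the heart.
\end{proof}

\section{Frobenius twists}

The map $g$ is only defined modulo $\tau$, so it is a purely algebraic datum. In \ref{sub:constancy} we show that its Frobenius twist is defined topologically to high order. In \ref{sub:equations} we combine this with the Hasse--Witt operator.

Throughout, $\Phi(X)=\Theta\otimes_\Sg X^{\otimes p}$ is the functor of \ref{window}, with $\ell=4n$. On free objects of small rank it is a topological version of the Frobenius twist modulo $p$.

\subsection{Invariance of the twisted line}\label{sub:constancy}

\begin{theorem}\label{constancy}
There is a map $\psi\colon\Phi(L)\to\Phi(\nu Q)\otimes B_{n+3}$ in $\D$ such that $u\psi$ is the composite of $\Phi(y)$ with the unit of $B_{n+3}$, for some map $y\colon uL\to u\nu Q$ which lifts a generator of $\kappa\otimes E_{2e}$.
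\end{theorem}

\begin{proof}
We work in the deformation $\wt\C$ of appendix \ref{app:def}, formed with respect to the algebra $k\in\C$. We abbreviate $h\nu Q$ to $\wt Q$ and put
\[ N=\Phi(\wt Q)\otimes\wt B_{n+3}. \]
Since $\Lambda^n\wt Q=0$, the object $\Phi(\wt Q)$ is an extension of objects $\Sigma^dhY$ with $d\ge2-n$ by \ref{smallrank}. So \ref{levels} shows:
\begin{equation}\label{target}
\text{every map from an object of level $\ge2n+1$ to $N$ is null.}
\end{equation}

\emph{Step 1: a correspondence from $hM$ to $\wt Q$.} By \ref{lifting} the map $g$ lifts to a map $hM\to\wt Q\otimes hO\otimes\wt B_3$. Let $X$ be its pullback along the unit $\wt Q\to\wt Q\otimes hO\otimes\wt B_3$, and put $X'=X\times_{hM}hM'$. Both $X\to hM$ and $X'\to hM'$ have the same fiber $F$ as this unit.

The cofiber sequence $\one\to O\to\Sigma\one(1)$ splits after tensoring with $k$, so $h$ preserves it. Hence there is a cofiber sequence $V_1\to F\to V_2$ with
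\[ V_1=\Sigma^{-1}h(\Sigma\nu Q(1)),\qquad V_2=\wt Q\otimes hO\otimes\wt J^{\otimes3}. \]
Here $V_1$ has level $\ge1$ and $V_2$ has level $\ge3$. Moreover $\Lambda^nV_1=\Sigma^{-n}h(\Sigma^n\Lambda^n(\nu Q(1)))=0$.

\emph{Step 2: the map $\Phi(X)\to\Phi(\wt Q)\to N$ is null on $\Phi(X')$.} The composite $X'\to\wt Q\to\wt Q\otimes hk$ factors over $hM'\to h(\nu Q\otimes k)$, which is null by \ref{crystal}. So $X'\to\wt Q$ lifts to $\wt Q\otimes\wt J$. The cells of $\Theta$ have dimension $\le4n$. Therefore $\Phi(\wt Q\otimes\wt J)$ has level $\ge p-4n\ge2n+1$. By \eqref{target} we obtain a map $\Phi(X)/\Phi(X')\to N$.

\emph{Step 3: this map factors over $\Phi(hM)/\Phi(hM')$.} Let $H$ be the fiber of $\Phi(X)/\Phi(F)\to\Phi(hM)$. Filter $X^{\otimes p}$ by the number of factors $F$, and then by the number of factors $V_1$. This gives a finite filtration of $H$ with layers
\[ \Theta\otimes_{\Sg_{a_1}\times\Sg_{a_2}\times\Sg_{a_3}}\bigl(V_1^{\otimes a_1}\otimes V_2^{\otimes a_2}\otimes hM^{\otimes a_3}\bigr),\qquad a_1+a_2+a_3=p,\quad 0<a_3<p. \]
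We have $\Lambda^nV_1=0$ and $\Lambda^{n+2}hM=0$. So by \ref{cross} the layers with $a_2\le2n$ vanish. The other layers have level $\ge3(2n+1)-4n=2n+3$.

The same holds for the object $H'$ formed with $X'$ and $hM'$. The fiber of $\Phi(X)/\Phi(X')\to\Phi(hM)/\Phi(hM')$ is $H/H'$, which has level $\ge2n+2$. Now \eqref{target} gives the factorization.

\emph{Step 4: return to $\C$.} The fiber of $\Phi(M)/\Phi(M')\to\Phi(L)$ is filtered by cross terms in $M'$ and $L$, and these vanish by \ref{cross}. So applying the functor $\re$ gives a map $\psi$ such that the two composites
\[ \Phi(\re X)\to\Phi(L)\xrightarrow{\psi}\Phi(\nu Q)\otimes B_{n+3},\qquad \Phi(\re X)\to\Phi(\nu Q)\to\Phi(\nu Q)\otimes B_{n+3} \]
are homotopic. The map $\re X\to M\to L$ has connective fiber, so it has a section on underlying objects. Let $y$ be the composite of such a section with $u\re X\to u\nu Q$. Then $u\psi$ is as claimed. The reduction of $y$ modulo $\m$ is given by $g$, so it generates $\kappa\otimes E_{2e}$.
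\end{proof}

\subsection{The equations}\label{sub:equations}

\begin{theorem}\label{exeq}
There is a system of equations of order $n+3$.
\end{theorem}

\begin{proof}
By \ref{smallrank} the map $\varphi$ restricts to a map $\Phi(Q)\to\Sigma Q'$, and $\Phi(\nu Q)$ is an extension of objects $\Sigma^d\nu P'$ with $d\ge2-n$. By \ref{lift} there is a lift $\Phi(\nu Q)\to\Sigma\nu Q'$. Composing it with $\psi$ and using $\Phi(L)\simeq L^{\otimes p}/p$, we get a map
\[ L^{\otimes p}/p\to\Sigma\nu Q'\otimes B_{n+3}. \]
Let $U$ be the tensor product of $L^{\otimes p}$ with the dual of $\nu Q'$. It is free of rank $n-1$. The dual of $\one/p$ is $\Sigma^{-1}\one/p$, so our map is adjoint to a map $\sigma\colon U\to B_{n+3}/p$.

By \ref{constancy}, the components of $u\sigma$ are the reductions modulo $\m^{n+3}$ of the coordinates of $\varphi\circ\Phi(y)\in E_0Q'/p$. These generate the maximal ideal by \ref{hassewitt}.
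\end{proof}

\section{The main theorem and applications}\label{sec:appl}

\subsection{Local Smith--Toda complexes}

\begin{theorem}\label{main}
Let $n\ge1$ and let $p>6n$ be a prime. Then there is a homotopy commutative and associative $E(n)$-local ring spectrum $V$ with an isomorphism of $E(n)_*E(n)$-comodules
\[ E(n)_*V\cong E(n)_*/(p,v_1,\dots,v_{n-1}). \]
\end{theorem}

\begin{proof}
For $n=1$ take the localized Moore spectrum. Let $n\ge2$ and put $r=\lfloor(n+2)/3\rfloor$. Then $3r+1\le n+3$, and $qr\ge12n\cdot n/3>n^2+3n$. So \ref{exeq} provides a system of equations of the order assumed in section \ref{sec:real}. Let $X$ be the object of \ref{existence} and put $V=\tau^{-1}X$. By \ref{ring} it is a homotopy commutative and associative $K(n)$-local ring spectrum. Its unit induces an isomorphism $\bar E_*/\m\cong\bar E_*V$, and hence $E_*/\m\cong E_*V$.

Since these groups are finite in each degree, $V$ is a retract of the localization of a finite spectrum of type $n$ \cite[Theorem 8.5]{HS}. So its completed and uncompleted homology agree, and $E(n)_*V$ is $I_n$-power torsion. On such modules the base change along $E(n)_*\to E_*$ is exact and faithful. Therefore the unit $E(n)_*\to E(n)_*V$, which is a map of comodules, is surjective with kernel $I_n$.
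\end{proof}

\begin{example}
The first pair covered by \ref{main} and not by the bound $n^2\le2p-1$ of \cite{KSS} is $(n,p)=(13,79)$. At height $100$ the theorem applies to all primes $p\ge601$, while that bound requires $p>5000$.
\end{example}

\subsection{Simple comodules and Morava $K$-theory}

\begin{corollary}
For $p>6n$ every simple $E(n)_*E(n)$-comodule is realizable.
\end{corollary}

\begin{proof}
By \cite{HS2} every simple comodule is a shift of $E(n)_*/I_n$.
\end{proof}

\begin{corollary}
For $p>6n$ there is an $E$-module $K$ with $\pi_*K=E_*/\m$ on which $G$ acts coherently and compatibly with its action on $E$. Its descent spectral sequence
\[ H^s_c(G;E_t/\m)\Longrightarrow\pi_{t-s}V \]
is multiplicative.
\end{corollary}

\begin{proof}
Take $K=E\otimes V$ with the action on the first factor.
\end{proof}

The $E_2$-term is the mod $p$ cohomology of the stabilizer group. Computations of it, such as those in \cite{Sal}, are usually given a topological meaning under the hypothesis that $V(n-1)$ exists. For $p>6n$ the spectrum $V$ can take the place of its localization.

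\begin{remark}\label{limits}
We have not tried to optimize the constant $6$. Lemma \ref{vanishing} holds for all $p>n+1$, and we do not know whether Theorem \ref{main} does. We also make no claim that $V$ is unique, or that it has a self map inducing multiplication by $v_n$.
\end{remark}

\appendix

\section{Cell structures over the symmetric group}\label{app:cells}

For a spectrum $Z$ and an object $V$ with actions of a finite group $H$ we write $Z\otimes_HV=(Z\otimes V)_{hH}$. If $Z$ is a perfect $S_{(p)}[H]$-module, this makes sense in every idempotent complete $p$-local stable category and commutes with exact functors.

\begin{remark}
Let $P_i=\Lambda^i\Z_{(p)}^p$ be the exterior powers of the permutation module of $\Sg$. Then $P_0$ is trivial and $P_p$ is the sign representation. For $0<i<p$ the module $P_i$ is induced from a character of $\Sg_i\times\Sg_{p-i}$, so it is projective. Let $\mathbf{P}_i$ be the projective $S_{(p)}[\Sg]$-module with $\pi_0\mathbf{P}_i=P_i$. We have
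\begin{equation}\label{schur}
\mathbf{P}_i\otimes_\Sg X^{\otimes p}\simeq\Lambda^iX\otimes\Sym^{p-i}X .
\end{equation}
The Koszul complexes of the diagonal vector and of the sum functional are exact. Splicing them along $P_0$ gives a projective resolution
\[ \cdots\to P_{p-1}\to\cdots\to P_2\to P_1\to P_1\to P_2\to\cdots\to P_{p-1}\to P_p\to0 . \]
Let $T$ be a $p$-local sphere of dimension $2-p$ with an action of $\Sg$ and with homology $P_p$. By the Hurewicz theorem $T$ has a cell filtration $T^{(d)}$ realizing this resolution. Its layer in dimension $d$ is $\Sigma^d\mathbf{P}_{1-d}$ for $2-p\le d\le0$, and $\Sigma^d\mathbf{P}_d$ for $1\le d\le p-1$.
\end{remark}

\begin{definition}\label{window}
Fix $\ell$ with $2\le\ell\le p-2$. We put $\Theta=T^{(\ell)}/T^{(-\ell)}$ and $\Phi(X)=\Theta\otimes_\Sg X^{\otimes p}$. Thus $\Theta$ has the cells $\mathbf{P}_\ell,\dots,\mathbf{P}_1,\mathbf{P}_1,\dots,\mathbf{P}_\ell$ in dimensions $1-\ell,\dots,\ell$.
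\end{definition}

\begin{remark}\label{smallrank}
Suppose that $\Lambda^{d+1}X=0$ with $d\le\ell$. By \eqref{schur} only the cells of $\Theta$ in dimensions $1-d,\dots,d$ contribute to $\Phi(X)$. Also $T^{(-\ell)}\otimes_\Sg X^{\otimes p}=0$, so there is a natural map $\Phi(X)\to T\otimes_\Sg X^{\otimes p}$.

If $d=1$, then $\Sg$ acts trivially on $X^{\otimes p}$ up to homotopy. The map $P_1\to P_0\to P_1$ is multiplication by $p$ on coinvariants, so $\Phi(X)\simeq X^{\otimes p}/p$.
\end{remark}

\begin{lemma}\label{cross}
Let $H=\Sg_{a_1}\times\Sg_{a_2}\times\Sg_{a_3}$ with $a_1+a_2+a_3=p$ and $0\le a_j<p$. Suppose that $\Lambda^{d_1+1}V_1=0$, $\Lambda^{d_3+1}V_3=0$ and $d_1+a_2+d_3\le\ell$. Then
\[ \Theta\otimes_H\bigl(V_1^{\otimes a_1}\otimes V_2^{\otimes a_2}\otimes V_3^{\otimes a_3}\bigr)=0 . \]
\end{lemma}

\begin{proof}
The homology of $\Theta$ is concentrated in dimensions $1-\ell$ and $\ell$. The order of $H$ is prime to $p$, so the two Koszul complexes split over $H$, and both homology groups are $H$-summands of $P_{\ell+1}$. Hence, as an $S_{(p)}[H]$-module, $\Theta$ is an extension of two shifted summands of $\mathbf{P}_{\ell+1}$. Finally, tensoring the given object with $\mathbf{P}_{\ell+1}$ over $H$ yields
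\[ \bigoplus_{i_1+i_2+i_3=\ell+1,\ i_j\le a_j}\ \bigotimes_j\ \Lambda^{i_j}V_j\otimes\Sym^{a_j-i_j}V_j , \]
and every summand has $i_1>d_1$ or $i_3>d_3$.
\end{proof}

\section{The deformation attached to an Adams tower}\label{app:def}

The following result is due to Patchkoria and Pstr\k{a}gowski \cite[\S5]{PP}. In this generality it is recorded in \cite[\S4]{Bur}; we have passed to the idempotent completion.

\begin{theorem}\label{def}
Let $\C$ be a small idempotent complete stably symmetric monoidal category, and let $k$ be a commutative algebra in $\C$. Then there are an idempotent complete stably symmetric monoidal category $\wt\C$, an additive symmetric monoidal functor $h\colon\C\to\wt\C$ and an exact symmetric monoidal functor $\re\colon\wt\C\to\C$ with $\re\circ h\simeq\mathrm{id}$, such that:
\begin{itemize}
\item[(i)] $h$ is fully faithful.
\item[(ii)] $h$ preserves the cofiber sequences which split after tensoring with $k$.
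\item[(iii)] $[hX,\Sigma^sh(k\otimes Y)]=0$ for all $X,Y\in\C$ and $s>0$.
\end{itemize}
\end{theorem}

\begin{definition}
An object of $\wt\C$ has {\bf level $\ge a$} if it is obtained by finitely many extensions and retracts from objects $\Sigma^{-i}hX$ with $i\ge a$. Let $\wt J$ be the fiber of $\one\to hk$, and let $\wt B_m$ be the cofiber of $\wt J^{\otimes m}\to\one$.
\end{definition}

Levels add under tensor products, and suspension lowers the level by one. By (ii) we have $\wt J\simeq\Sigma^{-1}h(\Sigma J)$, which has level $\ge1$. So $\re\wt B_m=B_m$, and $\wt B_m$ has the layers
\begin{equation}\label{layers}
\wt J^{\otimes j}\otimes hk\simeq\Sigma^{-j}h\bigl((\Sigma J)^{\otimes j}\otimes k\bigr),\qquad0\le j<m .
\end{equation}

\begin{lemma}\label{levels}
Every map from an object of level $\ge m-d$ to $\Sigma^dhY\otimes\wt B_m$ is null.
\end{lemma}

\begin{proof}
This follows from \eqref{layers} and \ref{def}(iii).
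\end{proof}

\begin{lemma}\label{lifting}
The functor $\re$ induces a bijection $[hX,hY\otimes\wt B_m]\to[X,Y\otimes B_m]$.
\end{lemma}

\begin{proof}
Consider the objects $V$ for which $\re$ induces an equivalence on the space of maps $hX\to V$. They are closed under finite limits and include the image of $h$ by \ref{def}(i). By \eqref{layers}, $hY\otimes\wt B_{j+1}$ is the fiber of a map from $hY\otimes\wt B_j$ to the $(j-1)$-fold loops on an object in the image of $h$. The claim follows by induction, starting from $\wt B_1=hk$.
\end{proof}

\begin{thebibliography}{GIKR}

\bibitem[Ang]{Ang} V. Angeltveit, \emph{The Smith--Toda complex $V(4)$ exists for $p\ge11$}, arXiv:2610.23215.

\bibitem[Bie]{Bie} G. Biedermann, \emph{Interpolation categories for homology theories}, J. Pure Appl. Algebra 208 (2007).

\bibitem[Bur]{Bur} R. Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.

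\bibitem[DH]{DH} E. Devinatz and M. Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004).

\bibitem[GIKR]{GIKR} B. Gheorghe, D. Isaksen, A. Krause and N. Ricka, \emph{$\mathbb{C}$-motivic modular forms}, J. Eur. Math. Soc. 24 (2022).

\bibitem[GH]{GH} P. Goerss and M. Hopkins, \emph{Moduli spaces of commutative ring spectra}, in: Structured ring spectra, London Math. Soc. Lecture Note Ser. 315, 2004.

\bibitem[HS1]{HS} M. Hovey and N. Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999), no. 666.

\bibitem[HS2]{HS2} M. Hovey and N. Strickland, \emph{Comodules and Landweber exact homology theories}, Adv. Math. 192 (2005).

\bibitem[KKOS]{KKOS} R. Kato, Y. Kawamoto, H. Okajima and K. Shimomura, \emph{Generalized Moore spectra and Hopkins' Picard groups for a smaller chromatic level}, arXiv:2111.03291.

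\bibitem[KSS]{KSS} R. Kato, K. Shimomura and M. Shimomura, \emph{A note on the Greek letter elements of the homotopy of the $L_n$-local spheres}, arXiv:2507.02155.

\bibitem[Mat]{Mat} A. Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).

\bibitem[May]{May} J. P. May, \emph{A general algebraic approach to Steenrod operations}, in: Lecture Notes in Math. 168, Springer, 1970.

\bibitem[Mes]{Mes} W. Messing, \emph{The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[Nav]{Nave} L. Nave, \emph{The Smith--Toda complex $V((p+1)/2)$ does not exist}, Ann. of Math. 171 (2010).

\bibitem[OAI]{OAI} OpenAI, \emph{Finite Smith--Toda complexes at varying primes}, preprint, September 2026, github.com/openai/math.

\bibitem[PP]{PP} I. Patchkoria and P. Pstr\k{a}gowski, \emph{Adams spectral sequences and Franke's algebraicity conjecture}, arXiv:2110.03669.

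\bibitem[Pet]{Pet} A. Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, arXiv preprint, 2023.

\bibitem[Pst]{Pst} P. Pstr\k{a}gowski, \emph{Chromatic homotopy is algebraic when $p>n^2+n+1$}, arXiv:1810.12250.

\bibitem[Rav]{Rav} D. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, Princeton, 1992.

\bibitem[Sal]{Sal} A. Salch, \emph{Ravenel's May spectral sequence collapses immediately at large primes}, arXiv:2312.17185.

\bibitem[SY]{SY} K. Shimomura and Z. Yosimura, \emph{$BP$-Hopf module spectrum and $BP_*$-Adams spectral sequence}, Publ. Res. Inst. Math. Sci. 22 (1986).

\bibitem[Tat]{Tate} J. Tate, \emph{$p$-divisible groups}, in: Proceedings of a conference on local fields, Springer, 1967.

\bibitem[Tod]{Toda} H. Toda, \emph{On spectra realizing exterior parts of the Steenrod algebra}, Topology 10 (1971).

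\end{thebibliography}

\end{document}
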